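# The time–correlation trade-off for matching correlated Erdős–Rényi graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ding and Li showed that two $\rho$-correlated copies of $G(n,q)$ can be matched in polynomial time when $\rho$ is constant and the average degree $d=nq$ is $n^{\Omega(1)}$. We give exact recovery algorithms for degrees down to the information-theoretic threshold and for correlations $\rho=d^{-o(1)}$. Below Otter's threshold the running time is $n^{K}$ with $K\approx\tau(\rho^2)^{-\log n/\log d}$, where $\tau$ is the generating function of unlabelled rooted trees. We prove a low-degree lower bound with the same growth rate. Above Otter's threshold our algorithm runs in matrix multiplication time, and in time $n^{2+o(1)}$ when $d=n^{o(1)}$.

## 1. Introduction

Let $\pi$ be a uniform permutation of $V=[n]$. We observe graphs $G,G'$ on $V$. Given $\pi$, the pairs $(G_{ij},G'_{\pi(i)\pi(j)})$, $i<j$, are independent, and each consists of two Bernoulli$(q)$ variables with correlation $\rho$. *Exact recovery* means finding $\pi$ with probability $1-o(1)$. Put
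$$d=nq,\qquad L=\frac{\log n}{\log d},\qquad \lambda=nq\,(q+\rho(1-q)).$$
Our algorithms assume that, for some fixed $\zeta>0$,
$$q\le \tfrac12,\qquad \rho=d^{-o(1)},\qquad \lambda\ge(1+\zeta)\log n. \tag{A}$$
The last condition is necessary up to the factor $1+\zeta$ [12].

Let $t_k$ be the number of unlabelled rooted trees with $k$ vertices, and set
$$\tau(x)=\sum_{k\ge1}t_kx^k,\qquad T(x)=\frac{\tau(x)}x=\prod_{k\ge1}(1-x^k)^{-t_k}.$$
The radius of convergence is Otter's constant $x_*\approx0.338$, and $\tau(x_*)=1$ [11]. In particular $x\le\tau(x)\le3x$ on $[0,x_*]$.

### 1.1 Best previous results

* **Polynomial degree.** For $q=n^{-\alpha+o(1)}$ with $\alpha<1$ and constant $\rho$, Ding and Li [5] achieve exact recovery in time $O(n^{\kappa+3})$. Their unoptimized $\kappa(\alpha,\rho)$ is at least $10^{34}\rho^{-20}$, even for $\alpha=0$. Huang, Jiao, Li and Li [7] give a polynomial-time algorithm for geometric graphs of constant density and constant correlation.
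* **Other results for small correlation.** Barak et al. [2] obtain time $n^{O(\log n)}$ for correlation $(\log n)^{-o(1)}$ in certain degree ranges. Mossel and Xu [10] obtain time $\exp(n^{O(\varepsilon)})$ for constant $\rho$ and $d\le n^{\varepsilon}$, with $\varepsilon$ fixed.
* **Above Otter's threshold.** For constant $\rho^2>x_*$, Mao, Wu, Xu and Yu [9] achieve exact recovery in polynomial time, with an exponent that diverges as $\rho^2\downarrow x_*$. Cheng, Wang and Ying [3] obtain time $n^{2+o(1)}$ for almost exact recovery when $d$ is polylogarithmic.
* **Lower bounds.** Ding, Du and Li [4] show that polynomials of degree $D=O(1/\rho)$ fail to detect the correlation. For $d=n^{o(1)}$ and constant $\rho^2<x_*$, they show failure when $\log D=o(\min\{L,\sqrt{\log n}\})$.

### 1.2 New results

**Theorem 1 (all densities, vanishing correlation).** For every $\varepsilon\in(0,1)$ there is $C_\varepsilon$ with the following property. Assume (A) and $\rho^2\le x_*$. Then exact recovery is possible in time $n^{K+C_\varepsilon}$, where
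$$K\le C_\varepsilon\big(\rho^{\varepsilon}\,\tau(\rho^2)\big)^{-L}.$$
If the images of $K$ prescribed vertices are given, time $n^{C_\varepsilon}$ suffices.

**Theorem 2 (the Ding–Li regime).** Let $q=n^{-\alpha+o(1)}\le1/2$, with $\alpha\in[0,1)$ and $\rho\in(0,1]$ constant. Exact recovery is possible in time $O(n^{C(\alpha,\rho)})$, where, for an absolute constant $C_0$,
$$C(\alpha,\rho)=C_0\,(2/\rho)^{2/(1-\alpha)}\log(2/\rho).$$

**Theorem 3 (above Otter's threshold).** Assume (A), and let $\rho^2>x_*$ be constant. Exact recovery is possible in time $n^{o(1)}\min\{n^2d,n^{\omega}\}$, where $\omega<2.38$ is the matrix multiplication exponent.

Let $\mathbb P$ be the law of $(G,G')$, and let $\mathbb Q$ be the law of two independent copies of $G(n,q)$. A statistic $f$ *strongly separates* them if $\operatorname{Var}_{\mathbb P}f+\operatorname{Var}_{\mathbb Q}f=o\big((\mathbb E_{\mathbb P}f-\mathbb E_{\mathbb Q}f)^2\big)$.

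**Theorem 4 (matching low-degree bound).** For every $\varepsilon\in(0,1)$ there is $c_\varepsilon>0$ with the following property. Assume $q\le1/2$, $d\to\infty$, $\rho=d^{-o(1)}$, $\rho^2\le x_*$, and
$$D\le c_\varepsilon\big(\rho^{-\varepsilon}\,\tau(\rho^2)\big)^{-L}.$$
Then no $f(G,G')$ of degree at most $D$ in the entries of $G'$ strongly separates $\mathbb P$ and $\mathbb Q$. The dependence of $f$ on $G$ may be arbitrary.

Suppose (A) holds, and either $\rho\to0$, or $\rho^2<x_*$ is constant and $d=n^{o(1)}$. Neither case is covered by [5]. Letting $\varepsilon\to0$ slowly in Theorems 1 and 4, both $\log K$ and $\log D$ become
$$(1+o(1))\,\frac{\log n}{\log d}\,\log\frac1{\tau(\rho^2)}.$$
For example:

* If $d=(\log n)^b$ with $b>1$ and $\rho^2<x_*$ is constant, the time is $\exp(n^{(c+o(1))/\log\log n})$ with $c=b^{-1}\log(1/\tau(\rho^2))$.
* If $q=n^{-\alpha+o(1)}$ and $\rho=(\log n)^{-b}$ with $b>0$, the time is $\exp((\log n)^{1+2b/(1-\alpha)+o(1)})$.

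Theorem 4 also matches the power $2/(1-\alpha)$ in Theorem 2.

Theorem 4 is an unconditional statement about polynomial tests. It is evidence for a running-time lower bound only through the usual heuristic relating degree $D$ to time $n^{\tilde O(D)}$, and the reduction from detection to recovery (see [4]).

### 1.3 Method and credit

The main tool is a black-box amplifier (Section 3). It turns any procedure that lists vertex pairs with a large enough signal-to-noise ratio into an exact recovery algorithm. For constant $\rho$, a constant ratio suffices. Sections 4–6 construct such procedures from few seeds. Section 7 proves the lower bound by treating dense subgraphs in $L^1$ and the remaining edges in $L^2$.

Several ingredients come from earlier work:

* Guessing seeds is used in [5, 10]. Gaining independence by requiring a test to survive all vertex deletions is an idea of [10], which we apply recursively to blocks.
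* Signed tree counts are used in [9], and Gaussian limits of tree statistics appear in [6].
* Paths with attached seeds are used at constant density in [7].
* The final clean-up is percolation matching [13, 9].
* That rare dense subgraphs must be discounted in the lower bound was observed in [4].

## 2. Preliminaries

Algorithms are randomized, know the parameters, and use unit-cost arithmetic. Throughout, $n$ is large.

In Sections 2–6 we assume (A) and name each vertex of $G'$ by its preimage under $\pi$. The pairs $(i,i)$ are then *true* and all other pairs are *false*. The algorithms do not use these names, and all bounds are uniform in $\pi$.

We have $d\ge\lambda\ge d\rho\ge\log n$. The last inequality follows from the bound on $\lambda$ if $nq^2\le1$, and from $d\rho=d^{1-o(1)}$ otherwise.

**Seeds and partial overlap.** The *seeds* form a fixed set $\Sigma$ of $K=n^{o(1)}$ vertices whose images are known. The bound in Theorem 1 is $n^{o(1)}$, because $\rho^{-L}=n^{o(1)}$.

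For $\Sigma\subseteq U\subseteq V$, let $\mathbb P_U$ be the model in which $G_e,G'_e$ have correlation $\rho$ if $e\subseteq U$ and are independent otherwise. The original model is $\mathbb P_V$. Procedures are not told $U$.

Put $A_e=(G_e-q)/\sqrt{q(1-q)}$, and define $B_e$ from $G'$ in the same way. We have $|A_e|\le q^{-1/2}$, and $A_e^2=1+\beta A_e$ with $\beta^2=(1-2q)^2/(q(1-q))\le1/q$. Hence
$$\mathbb E|A_e|^m\le q^{1-m/2}\quad(m\ge2),\qquad \mathbb EA_e^2B_e^2\le1+\rho/q. \tag{1}$$

**A spectral bound.** Let a graph $\Gamma$ on $V$ have independent edges with probabilities at most $\Lambda/n$, where $\Lambda\ge\log n$. Then $\|\Gamma-\mathbb E\Gamma\|\le C\sqrt\Lambda$ with probability at least $1-1/n$, for an absolute constant $C$ [8, Theorem 5.2]. On this event, the following hold simultaneously for all $Y\subseteq V$ and $\delta>0$:

* **(S1)** The subgraph induced on $Y$ has average degree at most $\Lambda|Y|/n+C\sqrt\Lambda$.
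* **(S2)** For all but $C^2n/(\delta^2\Lambda)$ vertices $a$, the number of neighbours of $a$ in $Y$ is within $\delta\Lambda$ of $\sum_{b\in Y}(\mathbb E\Gamma)_{ab}$.

**Lemma 5 (removing seeds).** An exact recovery algorithm with $K$ seeds and running time $t\ge n^2$ gives a seedless one with running time $O(n^Kt)$.

*Proof.* Try all images of $\Sigma$, stopping each run at time $t$. Return the output $\sigma$ that maximizes $\sum_eG_eG'_{\sigma(e)}$. It suffices to show that, with probability $1-o(1)$, the identity is the unique maximizer over all permutations.

Put $s_0=q+\rho(1-q)$ and $p_0=q/s_0$. Theorem 4 of [12] gives this conclusion when $p_0$ is bounded away from $1$ and $np_0s_0^2(1-\sqrt{p_0})^2\ge(1+\Omega(1))\log n$. This covers $d\le n^{1/4}$, since then $p_0\to0$ and $np_0s_0^2=\lambda$.

Now let $d>n^{1/4}$. A permutation $\sigma$ moving $k$ vertices moves $m\ge k(n-2)/2$ pairs $e$. For each moved pair, $G_e(G'_e-G'_{\sigma(e)})$ lies in $[-1,1]$, has mean $\rho q(1-q)$, and has variance at most $q$.

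Split the moved pairs into three classes so that $e$ and $\sigma(e)$ never share a class. Within a class the terms are independent. By Bernstein's inequality, the total is nonpositive with probability at most $3\exp(-\Omega(kd\rho^2))$. A union bound over the at most $n^k$ such permutations, and over $k$, finishes the proof. ∎

## 3. The amplifier

For $M\subseteq V\times V$, let $\mu=\mu(M)$ be the number of $a\in U$ with $(a,a)\in M$. For $S\ge1$, put $s=\min\{S,\sqrt{\log n}\}$. Call $M$ **$S$-good** if
$$\mu\ge\sqrt n,\qquad \rho^2\mu^2\ge S|M|,\qquad q\rho\mu\ge s. \tag{2}$$
The first and third conditions hold automatically when $\mu\ge n/4$.

A procedure is **$(S,\gamma,\delta)$-reliable** if, under every $\mathbb P_U$ with $|U|\ge\gamma n$, it outputs an $S$-good set with probability at least $1-\delta$.

**Proposition 6.** For every $\eta\in(0,1/2]$ there is a constant $S_\eta$ with the following property. Suppose $\mathcal A$ is $(S_\eta/\rho,\ 1-\eta,\ O((\log n)^{-1/2}))$-reliable. Then exact recovery is possible with the same seeds, $(\log n)^{o(1)}$ calls to $\mathcal A$, and additional time $n^{o(1)}\min\{n^2d,n^\omega\}$.

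### 3.1 One round

Given $\mathcal A$ and $S$, put $r=\lfloor s^{1/10}\rfloor$ and fix an integer $p$ with $2\le p\le r$. We define a new procedure $\mathcal A^+$.

In each graph separately, split the non-seed vertices into $p$ fixed blocks of nearly equal size. A *window* is a union of two blocks. For every window $W$ of $G$ and every window $W'$ of $G'$, do the following.

1. In copies of the two graphs, independently redraw all entries of $G$ meeting $W$ and all entries of $G'$ meeting $W'$. Run $\mathcal A$ on the result. Discard the pairs $(a,b)$ with $a\in W$ or $b\in W'$, and call the remaining set $M$.
2. Give every vertex of $G$, and every vertex of $G'$, an independent uniform label in $[r]$. Let $M_u$ consist of the pairs in $M$ whose two labels both equal $u$.
3. For $i\in W$ and $j\in W'$, use the original entries to compute
$$Z_u(i,j)=\sum_{(a,b)\in M_u}A_{ia}B_{jb}.$$
The pair $(i,j)$ *passes* if $Z_u(i,j)\ge S^{1/4}\sqrt{|M|}$ for all $u\in[r]$.

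The output $M^+$ is the set of non-seed pairs $(i,j)$ that pass for **all** windows $W\ni i$ and $W'\ni j$.

**Lemma 7.** There is an absolute constant $S_*$ such that the following holds. Let $S_*/\rho\le S\le n^{1/10}$ and $\gamma\ge1/2$. If $\mathcal A$ is $(S,\gamma,\delta)$-reliable, then $\mathcal A^+$ is
$$\big(\min\{S^{r/4},n^{1/10}\},\ \ \gamma+5/p,\ \ p^4(\delta+6n^{-1/2})\big)\text{-reliable}.$$
The same probability bound holds if we also require $\mu(M^+)\ge n/4$.

*Proof.* Choose $S_*$ so that $r\ge400$. Let $|U|\ge(\gamma+5/p)n$, and fix $W,W'$.

The redrawn pair has law $\mathbb P_{U\setminus(W\cup W')}$, and $|W\cup W'|\le5n/p$. Discarding removes no true pair indexed by $U\setminus(W\cup W')$. So $M$ is $S$-good with probability at least $1-\delta$.

Write $\mu=\mu(M)$. Each $\mu(M_u)$ is $\mathrm{Bin}(\mu,r^{-2})$. Since $\mu\ge\sqrt n$, all of them are at least $\mu/(2r^2)$, except with probability $n^{-1/2}$. Condition on such a set $M$ and such labels.

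Let $W_0=W\cap W'$. Step 1 used no original entry of either graph that meets $W_0$, and no pair in $M$ has a coordinate in $W_0$. Therefore the rows
$$(A_{ia},B_{ia})_{a\notin W_0},\qquad i\in W_0,$$
are still independent and have their original laws. For $i,j\in W_0$, the value $Z_u(i,j)$ depends only on rows $i$ and $j$.

*False pairs.* Let $i\ne j$ lie in $W_0$. The variables $Z_1(i,j),\dots,Z_r(i,j)$ are independent and centred, with variances at most $|M|$. By Chebyshev's inequality,
$$\Pr[(i,j)\text{ passes}]\le S^{-r/2}. \tag{3}$$
Vertex-disjoint pairs pass independently, so the number of passing false pairs in $W_0^2$ has variance at most $4n^3$. It is at most $n^2S^{-r/2}+n^{7/4}$, except with probability $4n^{-1/2}$.

*True pairs.* Let $i\in W_0\cap U$. Then $\mathbb EZ_u(i,i)=\rho\mu(M_u)\ge\rho\mu/(2r^2)$. The term indexed by $(a,b)$ is uncorrelated with every other term except the one indexed by $(b,a)$. So (1) gives
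$$\operatorname{Var}Z_u(i,i)\le2|M|+\mu\rho/q.$$
By (2), the threshold is at most $\rho\mu S^{-1/4}\le\rho\mu/(4r^2)$. Hence $(i,i)$ fails to pass with probability at most
$$f:=16r^5\Big(\frac2S+\frac1{q\rho\mu}\Big)\le\frac{48r^5}{s}. \tag{4}$$
These events are independent over $i$. So at most $nf+n^{3/4}$ of them occur, except with probability $n^{-1/2}$.

*Combining windows.* Take a union bound over the at most $p^4$ choices of $(W,W')$. Every non-seed false pair lies in $W_0^2$ for at least one choice. A true pair $(i,i)$ is tested only when $i\in W_0$. Since $p\le r$ and $s\ge r^{10}$, we obtain
$$\mu(M^+)\ge|U|-K-48n/r-p^4n^{3/4}\ge n/4$$
and
$$|M^+|\le n+p^4(n^2S^{-r/2}+n^{7/4}).$$
Consequently
$$\frac{\rho^2\mu(M^+)^2}{|M^+|}\ge\frac{\rho^2}{48p^4}\min\{S^{r/2},n^{1/4}\}\ge\min\{S^{r/4},n^{1/10}\}.$$
The last step uses that $\rho^2/(48p^4)$ is at least $S^{-3}$ and is also $n^{-o(1)}$. ∎

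### 3.2 Proof of Proposition 6

**Iteration.** Start with $S_0=S_\eta/\rho$. In round $t\ge0$, apply Lemma 7 with $p_t=\lceil10/\eta\rceil2^t$. Since $\sum_t5/p_t\le\eta$, every resulting procedure is reliable under $\mathbb P_V$.

Take $S_\eta$ large. While $S_t\le\sqrt{\log n}$, we have $S_{t+1}\ge\exp(S_t^{1/10})$. After that, each round multiplies $\log S_t$ by $\Theta((\log n)^{1/20})$ until $S_t=n^{1/10}$. This value is therefore reached in $O(\log^*n)$ rounds. The requirement $p_t\le r$ holds throughout, because $S_t\ge\min\{2^{10t}S_\eta,n^{1/10}\}$ and $p_t=(\log n)^{o(1)}$.

Perform one more round. The number of calls to $\mathcal A$ is at most $\prod_tp_t^4=(\log n)^{o(1)}$. The total failure probability is thus at most $(\log n)^{-1/2+o(1)}$.

In the last round $S=n^{1/10}$, $r\to\infty$ and $\mu\ge n/4$. By (3) and a union bound, the output contains no false pair with probability $1-o(1)$. By (4) and $d\ge\log n$,
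$$p^4f=O\Big((\log n)^{9/20}\big(n^{-1/10}+(d\rho)^{-1}\big)\Big)=o(\rho).$$
So we have an error-free partial matching that misses $o(\rho n)$ vertices.

**Clean-up.** Put $\lambda_0=nq(1-q)\rho$, so that $\lambda=nq^2+\lambda_0$. Let $N(i,j)=\sum_aG_{ia}G'_{ja}$. For a small constant $c=c(\zeta)>0$, with probability $1-o(1)$,
$$N(i,j)<nq^2+c\lambda_0\quad\text{for all }i\neq j,\qquad N(i,i)\ge nq^2+2c\lambda_0\quad\text{for all }i. \tag{5}$$
To see this, note that the two laws are $\mathrm{Bin}(n-2,q^2)$ and $\mathrm{Bin}(n-1,\lambda/n)$.

* If $d>n^{1/4}$, Bernstein's inequality gives (5), because $\lambda_0^2/\lambda\ge n^{1/5}$.
* If $d\le n^{1/4}$, then $nq^2\le n^{-1/2}$, so $\Pr[N(i,j)\ge5]\le n^{-5/2}$ for $i\ne j$. Chernoff's bound and $\lambda\ge(1+\zeta)\log n$ give $\Pr[N(i,i)\le3c\lambda]=o(1/n)$ for small $c$.

Now repeat the following step. Match every unmatched pair $(i,j)$ for which at least $nq^2+c\lambda_0$ already matched pairs $(a,b)$ satisfy $G_{ia}G'_{jb}=1$. By (5), this never makes an error.

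Let $Y$ be the current unmatched set. By (S1), the average degree of $G\cap G'$ inside $Y$ is at most $\lambda|Y|/n+C\sqrt\lambda=o(\lambda_0)$. So at least half of the vertices of $Y$ have at most $c\lambda_0$ neighbours inside $Y$, and by (5) these are matched in the next step. Thus $O(\log n)$ steps complete the matching.

**Time.** Apart from the calls to $\mathcal A$, the work is dominated by polylogarithmically many $n\times n$ matrix products. In each, one factor is a matrix with $O(nd)$ nonzero entries plus a matrix of rank at most one. (Abort in the exponentially unlikely event that a graph has more than $nd$ edges.) This gives the stated bound. ∎

## 4. Signed counts of small trees

A *pattern* is a tree $H$ whose vertices are a root, some seeds, and $v(H)\ge1$ *free* vertices. The root and the seeds must be leaves. Patterns are taken up to isomorphisms that fix the root and each seed. Write $e(H)$ for the number of edges.

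For a set $Y$ of free vertices, let $e[Y]$ count the edges all of whose free endpoints lie in $Y$. Call $H$ **$\Delta$-balanced** if $n^{|Y|}q^{e[Y]}\ge\Delta$ for every nonempty $Y$.

There are $t_k$ seedless patterns with $k$ free vertices, and each has $k$ edges. They satisfy $e[Y]\le|Y|$, so they are $d$-balanced, and hence $(\log n)$-balanced.

A *copy* of $H$ at $i\notin\Sigma$ is a subgraph obtained by sending the root to $i$, fixing the seeds, and sending the free vertices injectively into $V\setminus(\Sigma\cup\{i\})$. Let $N_H$ be the number of such copies, and put
$$X_H(i)=N_H^{-1/2}\sum_{F\text{ a copy at }i}\ \prod_{e\in F}A_e.$$
Define $X'_H(i)$ from $B$ in the same way.

**Lemma 8.** Fix $h$, and let $1\le\Delta\le\sqrt n$ and $|U|=\gamma n\ge n/2$. Consider $\Delta$-balanced patterns with at most $h$ edges. Let $(g_H,g'_H)$ be pairs of standard Gaussians with correlation $\rho^{e(H)}\gamma^{v(H)}$, independent over $H$. Under $\mathbb P_U$, every monomial $f$ of degree at most $h$ satisfies
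$$\Big\|\frac1{|U\setminus\Sigma|}\sum_{i\in U\setminus\Sigma}f(X(i),X'(i))-\mathbb Ef(g,g')\Big\|_{L^2}=O_h(\Delta^{-1/4}).$$
If $f$ involves only one graph, the same holds for the average over $V\setminus\Sigma$.

*Proof.* Let $I\subseteq U\setminus\Sigma$ consist of one or two roots. For now, count only copies whose free vertices avoid $I$. We claim that every joint moment of bounded order equals its Gaussian counterpart up to $O(\Delta^{-1/2})$, with independent Gaussians for different roots.

Expand the moment as a sum over tuples $(F_1,\dots,F_k)$ of copies. Only tuples in which every edge is covered at least twice contribute. Group them into $O(1)$ *shapes*, according to which free vertices coincide.

For a subgraph $J$, let $w(J)=n^{v(J)}q^{e(J)}$, where $v$ counts free vertices. Then $w(J\cup J')w(J\cap J')=w(J)w(J')$. By (1), Hölder's inequality and $N_H\asymp n^{v(H)}$, a shape contributes at most a constant times
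$$w\Big(\bigcup_lF_l\Big)\prod_lw(F_l)^{-1/2}. \tag{6}$$

Let $F_{<l}$ and $F_{>l}$ be the unions of the earlier and later copies. Adding the copies in either order gives
$$w\Big(\bigcup_lF_l\Big)=\prod_l\frac{w(F_l)}{w(F_l\cap F_{<l})}=\prod_l\frac{w(F_l)}{w(F_l\cap F_{>l})}.$$
Put $J_l=F_l\cap F_{<l}\cap F_{>l}$. Since $F_l\subseteq F_{<l}\cup F_{>l}$, the two denominators multiply to $w(F_l)w(J_l)$. Therefore (6) equals $\prod_lw(J_l)^{-1/2}$.

We have $w(J_l)=1$ if $J_l$ has no free vertex, and $w(J_l)\ge\Delta$ otherwise. So the shapes in which some free vertex lies in three or more copies contribute $O(\Delta^{-1/2})$.

In the remaining shapes, each free vertex lies in exactly two copies. Two copies sharing a free vertex must then share all their edges at that vertex. The free vertices of a pattern are connected, so the two copies are equal. Thus the tuple consists of pairs of identical copies, with disjoint sets of free vertices.

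A pair from the same graph contributes a factor $1$. A pair from different graphs contributes $\rho^{e(H)}$ if its free vertices all lie in $U$, and $0$ otherwise. Summing gives Wick's formula, with error $O((K+1)/n)$. This proves the claim, which also shows that all moments of bounded order are bounded.

With $I=\{i\}$, the claim gives the mean of $f(X(i),X'(i))$ up to $O(\Delta^{-1/2})$. With $I=\{i,j\}$, omitting the copies through the other root changes each count by $O(n^{-1/2})$ in $L^2$, by orthonormality. Telescoping and Cauchy–Schwarz show that this changes a joint moment by $O(n^{-1/2})$. So the summands for $i\ne j$ have covariance $O(\Delta^{-1/2})$, and the bound follows.

The last statement is the case $U=V$, since the law of one graph does not depend on $U$. ∎

**Computing the counts.** Enumeration takes time $O_h(n^{h+1})$ per pattern.

When $\Delta=\log n$, colour coding [1] is faster. Colour each graph independently at random with $\lceil\log n\rceil$ colours, and keep only copies whose vertices have distinct colours. Dynamic programming over subtrees and colour sets computes these sums in time $n^2(\log n)^{O_h(1)}$. In the proof above, each tuple then receives a weight in $[1-O(1/\log n),1]$. So Lemma 8 holds for these counts as well.

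**Lemma 9.** Let $\eta\le1/2$ and $S\ge1$. Take $N$ distinct $\Delta$-balanced patterns, each with $e=O(1)$ edges and $v$ free vertices, where $1\le\Delta\le\sqrt n$. Put $\beta=\rho^e(1-\eta)^v$. If $N\beta^2\rho^2\ge256S$, then the procedure that outputs
$$M=\{(i,j)\in(V\setminus\Sigma)^2:\langle X(i),X'(j)\rangle\ge N\beta/2\}$$
is $(S,1-\eta,O(N^2\Delta^{-1/2}))$-reliable.

*Proof.* The Gaussian correlations all equal some $\beta'\ge\beta$, and $\operatorname{Var}\langle g,g'\rangle\le2N$. Apply Lemma 8 and Chebyshev's inequality. Except with probability $O(N^2\Delta^{-1/2})$, both of the following hold:

* The average of $(\langle X(i),X'(i)\rangle-N\beta')^2$ over $U\setminus\Sigma$ is at most $3N$.
* The matrices $\Gamma=\sum_iX(i)X(i)^\top$ and $\Gamma'=\sum_jX'(j)X'(j)^\top$ have Frobenius norm at most $2n\sqrt N$.

By the first, $(i,i)\notin M$ for at most a fraction $12/(N\beta^2)\le1/3$ of the $i\in U\setminus\Sigma$. So $\mu\ge n/4$.

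By the second, $\sum_{i,j}\langle X(i),X'(j)\rangle^2=\operatorname{tr}(\Gamma\Gamma')\le4n^2N$. So $|M|\le16n^2/(N\beta^2)$, and (2) follows. ∎

## 5. Theorems 2 and 3, and Theorem 1 for bounded $L$

**Proof of Theorem 3.** Choose $\eta$ with $\rho^2(1-\eta)^2>x_*$. Since $\limsup_k t_k^{1/k}=1/x_*$, there is a constant $k$ with
$$t_k\,(\rho(1-\eta))^{2k}\rho^2\ge256S_\eta/\rho.$$
Apply Lemma 9 to the seedless patterns with $k$ edges, using $\Delta=\log n$ and colour coding. Then apply Proposition 6 with no seeds. ∎

**Caterpillars.** Suppose $L$ is bounded. Fix an integer $m\ge1$, and put $\theta=L-1+1/m$.

Take a path of free vertices $z_0,\dots,z_{\lfloor m\theta\rfloor}$. For $u=0,\dots,m$, attach a leaf, called *terminal $u$*, to $z_{\lfloor u\theta\rfloor}$. Terminal $0$ is the root. Split $K=mk$ seeds into $m$ groups of size $k$, and let terminal $u\ge1$ be any seed from group $u$. This gives $N=k^m$ distinct patterns, each with $v\le e\le mL+2$.

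These patterns are $d^{1/m}$-balanced. The weight $n^{|Y|}q^{e[Y]}$ is multiplicative over the components of $Y$, so it suffices to check subpaths. If a subpath $Y$ carries $b$ terminals, then $e[Y]=|Y|-1+b$ and
$$n^{|Y|}q^{e[Y]}=d^{\,e[Y]-L(b-1)}.$$
For $b\le1$ this is at least $d$. For $b\ge2$ we have $|Y|-1>(b-1)\theta-1$. Hence $e[Y]>(b-1)(L+1/m)$, as required.

Take $\eta=1/2$ and
$$k=\big\lceil256\,S_{1/2}\,(2/\rho)^{2L+7/m}\big\rceil. \tag{7}$$
Since $\beta\ge(\rho/2)^{mL+2}$, we have $N\beta^2\rho^2\ge256S_{1/2}/\rho$. Also $N=n^{o(1)}$, while $\Delta=\min\{d^{1/m},\sqrt n\}=n^{\Omega(1)}$. Lemma 9 and Proposition 6 now give exact recovery from $K=mk$ seeds in time $n^{mL+O(1)}$. Lemma 5 removes the seeds.

**Proof of Theorem 2.** The hypotheses imply (A) and $L\to1/(1-\alpha)$. Take $m=\lceil\log_2(2/\rho)\rceil$ in (7), so that $(2/\rho)^{7/m}\le2^7$. The exponent $mk+mL+O(1)$ then has the stated bound. ∎

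**Proof of Theorem 1 for $L\le L_0(\varepsilon)$.** The constant $L_0$ is chosen in Section 6. Take $m=\lceil7/\varepsilon\rceil$, so that $K=O_\varepsilon(\rho^{-2L-\varepsilon})$. Since $\tau(\rho^2)\le3\rho^2$ and $1\le L\le L_0$, this is $O_\varepsilon\big((\rho^\varepsilon\tau(\rho^2))^{-L}\big)$. ∎

## 6. Theorem 1 for large $L$

We grow pairs of walks from the seeds for about $L$ steps. A plain step multiplies the ratio $\mu^2/|M|$ by about $\rho^2$. Filtering the walks by the local types of their vertices improves this factor to about $\rho^2T(\rho^2)=\tau(\rho^2)$.

Assume $L\ge3$. Then $q\le n^{-2/3}$ and $d\rho\le\lambda\le2d\rho$. Fix a small $\eta\le1/20$. All constants in this section depend only on $\eta$.

### 6.1 Types

Let $\mathcal H$ be the set of seedless patterns with at most $h$ edges. Partition $\mathbb R^{\mathcal H}$ into finitely many boxes with nonempty interior, indexed by $y\in[k]$.

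For $0\le\theta\le\sqrt{x_*}$, take independent standard Gaussian pairs $(g_H,g'_H)$ with correlations $\theta^{e(H)}$. Let $\phi_y$ be the probability that $g$ lies in box $y$. For $z=(y,y')$, let $P^\theta_z$ be the probability that $g$ and $g'$ lie in boxes $y$ and $y'$ respectively. Put
$$Q_z=\phi_y\phi_{y'},\qquad \chi_\theta=\sum_z(P_z^\theta)^2/Q_z.$$

The likelihood ratio of a Gaussian pair with correlation $c$, against an independent pair, has second moment $1/(1-c^2)$. Let $h\to\infty$ and refine the boxes dyadically. By martingale convergence,
$$\chi_\theta\uparrow\prod_{j\ge1}(1-\theta^{2j})^{-t_j}=T(\theta^2).$$
All these functions are continuous on $[0,\sqrt{x_*}]$, so the convergence is uniform by Dini's theorem. Fix $h$ and the boxes so that $\chi_\theta\ge(1-\eta)T(\theta^2)$ for all $\theta$.

By compactness, all $P^\theta_z$ are at least some $P_{\min}>0$. There is also $\eta_1\in(0,\eta]$ such that $P_z^{\gamma\theta}\ge(1-\eta)P_z^\theta$ for all $z$, $\theta$ and $\gamma\in[1-\eta_1,1]$.

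Write $P=P^\rho$ and $\chi=\chi_\rho$. From now on, work under $\mathbb P_U$ with $|U|\ge(1-\eta_1)n$.

The *type* of $i$ in $G$ is the box containing $(X_H(i))_{H\in\mathcal H}$, where the counts are computed as if there were no seeds. Define types in $G'$ likewise. For $z=(y,y')$, let $U_z$ be the set of vertices of $U$ with type $y$ in $G$ and type $y'$ in $G'$.

Gaussian laws are determined by their moments, box boundaries are null sets, and $\theta$ ranges over a compact set. So, by the method of moments, matching finitely many moments to a fixed accuracy determines all box probabilities within a factor $1\pm\eta$. Lemma 8 therefore shows that, with probability $1-O((\log n)^{-1/2})$:

* in each graph, at most $(1+\eta)\phi_yn$ vertices have type $y$, for every $y$;
* $|U_z|\ge(1-3\eta)P_zn$ for every $z$.

### 6.2 An expanding core

Put $d_1=(1+2\eta)d$ and $\lambda_1=(1-6\eta)\lambda$. Call a vertex *regular in $G$* if it has at most $d_1\phi_y$ neighbours of each type $y$. Define regularity in $G'$ likewise. Let $G^\cap$ be $G\cap G'$ restricted to $U$. Its edges are independent, each with probability $\lambda/n$.

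**Lemma 10.** There is a constant $c>0$ such that, with probability $1-O((\log n)^{-1/2})$, some set $U^*\subseteq U$ has the following properties.

1. It contains at least $K/2$ seeds, and its vertices are regular in both graphs.
2. For every $z$ and every $Y\subseteq U^*$ with $|Y|\le cn/\lambda$, at least $\lambda_1P_z|Y|$ vertices of $U_z\cap U^*$ have a $G^\cap$-neighbour in $Y$.

*Proof.* Let $Y_0$ consist of the vertices of $U$ that are irregular in either graph, or that have fewer than $(1-4\eta)\lambda P_z$ $G^\cap$-neighbours in some $U_z$. By the type counts above and (S2), $|Y_0|=O(n/\lambda)$.

Enlarge $Y_0$ by repeatedly adding a vertex with more than $\eta\lambda P_{\min}$ $G^\cap$-neighbours in the current set. The set cannot double in size. Otherwise, at that moment, it would have size $O(n/\lambda)$ and average degree at least $\eta\lambda P_{\min}$, contradicting (S1).

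Let $U^*$ be the complement in $U$ of the final set. Then $|U\setminus U^*|=O(n/\lambda)$, and
$$\text{every }a\in U^*\text{ has at least }(1-5\eta)\lambda P_z\ \ G^\cap\text{-neighbours in }U_z\cap U^*. \tag{8}$$

The construction ignores the seeds and commutes with permutations of $U$. So each seed lies outside $U^*$ with probability $\mathbb E|U\setminus U^*|/|U|=O((\log n)^{-1/2})$. Markov's inequality gives property 1.

For property 2, let $\deg_Y(i)$ count the $G^\cap$-neighbours of $i$ in $Y$, and put $b=\eta P_{\min}/2$. By (8), it suffices to show that
$$\sum_{i\in U}(\deg_Y(i)-1)_+\le2b\lambda|Y|\qquad\text{for all }Y\subseteq U\text{ with }|Y|\le cn/\lambda.$$
By (S1), the terms with $i\in Y$ total $O(\sqrt\lambda)|Y|\le b\lambda|Y|$.

For fixed $Y$ of size $m$, the variables $\deg_Y(i)$ with $i\notin Y$ are independent binomials of mean $\xi=m\lambda/n\le c$. They satisfy
$$\mathbb E\,\xi^{-(\deg_Y(i)-1)_+}\le1+\sum_{j\ge2}\xi^{1-j}\frac{\xi^j}{j!}\le \mathrm e^{\xi}.$$
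So their contribution exceeds $b\lambda m$ with probability at most $(\mathrm e\,\xi^b)^{\lambda m}$.

There are at most $(\mathrm e\lambda/\xi)^m$ sets of size $m$. With $c=\mathrm e^{-3/b}$, the product of these two bounds is at most $\mathrm e^{-\lambda m}$ for large $n$. Summing over $m$ gives $O(1/n)$. ∎

### 6.3 Propagation

For $\nu\in\mathbb Z_{\ge0}^{[k]^2}$, we define a set $M_\nu\subseteq V\times V$. Let $M_0$ be the set of true seed pairs. For $\nu\ne0$, consider a pair $(i,j)$, and let $z$ consist of the type of $i$ in $G$ and the type of $j$ in $G'$. Put $(i,j)$ in $M_\nu$ if $\nu_z\ge1$ and there is $(a,b)\in M_{\nu-\mathbf 1_z}$ such that

* $a$ is regular in $G$ and $b$ is regular in $G'$, and
* $G_{ia}=G'_{jb}=1$.

Write $t=\sum_z\nu_z$. For a probability vector $R$, let $R[\nu]=\binom t\nu\prod_zR_z^{\nu_z}$ be the multinomial probability. It satisfies $R[\nu]=\sum_{z:\nu_z\ge1}R_zR[\nu-\mathbf 1_z]$.

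Put $m_\nu=\frac K2\lambda_1^tP[\nu]$ and $c_1=cP_{\min}/4$. On the event of Lemma 10, we claim that
$$|M_\nu|\le Kd_1^{2t}Q[\nu],\qquad \mu(M_\nu)\ge\min\{m_\nu,c_1n\}. \tag{9}$$

The first bound follows by induction, since a regular pair produces at most $d_1^2Q_z$ pairs of type $z$.

For the second, let $Y_\nu=\{a\in U^*:(a,a)\in M_\nu\}$. We show by induction that $|Y_\nu|\ge\min\{m_\nu,c_1n\}$. The case $\nu=0$ is property 1. For $\nu\neq0$ there are two cases.

* Some $Y_{\nu-\mathbf 1_z}$ has more than $cn/\lambda$ elements. Applying property 2 to a subset of size $\lfloor cn/\lambda\rfloor$ gives $|Y_\nu|\ge c_1n$.
* Every $Y_{\nu-\mathbf 1_z}$ has size at most $cn/\lambda<c_1n$. By induction, each then has size at least $m_{\nu-\mathbf 1_z}$. The sets $U_z$ are disjoint, so property 2 gives $|Y_\nu|\ge\sum_z\lambda_1P_zm_{\nu-\mathbf 1_z}=m_\nu$.

This proves (9).

### 6.4 Choosing $\nu$

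Put
$$S=S_{\eta_1}/\rho,\qquad m^*=\frac S{q\rho},\qquad R_z=\frac{P_z^2}{\chi Q_z},\qquad t_0=\Big\lceil\frac{\log n}{\log(\lambda_1P_{\min})}\Big\rceil.$$
Then $K<\sqrt n\le m^*=o(n)$. Since $\lambda=d^{1-o(1)}$, we also have $t_0\le(1+\eta)L+1\le2L$.

Consider the random walk from $0$ that takes the step $\mathbf 1_z$ with probability $R_z$. Stop it when first $m_\nu\ge m^*$. Since $m_\nu\ge\frac12(\lambda_1P_{\min})^t$, it stops by time $t_0$. Each step multiplies $m_\nu$ by at most $\lambda t_0$.

There are at most $(t_0+1)^{k^2}$ possible stopping points, and the walk stops at $\nu$ with probability at most $R[\nu]$. So some $\nu$ satisfies
$$t\le t_0,\qquad R[\nu]\ge(t_0+1)^{-k^2},\qquad m^*\le m_\nu\le2St_0n. \tag{10}$$
These conditions involve only the parameters. Our procedure finds such a $\nu$ and outputs $M_\nu$. This takes time $n^{O_\eta(1)}$, because only polylogarithmically many sets are computed.

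By (9) and (10), $\mu(M_\nu)\ge m^*$, which gives the first and third conditions in (2). Also $\mu(M_\nu)\ge c_1m_\nu/(2St_0)$.

Write $\tau=\tau(\rho^2)$. We have $P[\nu]^2/Q[\nu]=\chi^tR[\nu]$ and
$$\frac{\lambda_1^2\chi}{d_1^2}\ge\frac{(1-6\eta)^2(1-\eta)}{(1+2\eta)^2}\,\rho^2T(\rho^2)\ge(1-17\eta)\tau.$$
Since $\tau\le1$ and $t\le t_0$, it follows that
$$\frac{\rho^2\mu(M_\nu)^2}{|M_\nu|}\ge\frac{\rho^2c_1^2K}{16S^2(t_0+1)^{k^2+2}}\big((1-17\eta)\tau\big)^{t_0}.$$
From $\tau\ge\rho^2$ we get $\tau^{t_0}\ge\tau^L\rho^{2\eta L+2}$. So the right side is at least $S$ once
$$K\ge C_\eta L^{k^2+2}\rho^{-7}\,\big(\rho^{-2\eta}(1-17\eta)^{-2}\big)^L\,\tau^{-L}.$$

Recall that $\rho\le\sqrt{x_*}<0.6$. First choose $\eta=\eta(\varepsilon)$ so that $\rho^{-2\eta}(1-17\eta)^{-2}\le\rho^{-\varepsilon/2}$ for all such $\rho$. Then choose $L_0(\varepsilon)\ge3$ so that $C_\eta L^{k^2+2}\rho^{-7}\le\rho^{-\varepsilon L/2}$ for all such $\rho$ and all $L\ge L_0$.

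For $L\ge L_0$ and $K=\lceil(\rho^\varepsilon\tau)^{-L}\rceil$, the procedure is therefore $(S_{\eta_1}/\rho,\,1-\eta_1,\,O((\log n)^{-1/2}))$-reliable. Proposition 6 and Lemma 5 complete the proof of Theorem 1. ∎

## 7. Proof of Theorem 4

We return to the observed vertex labels, and again write $\tau=\tau(\rho^2)$.

Let $F$ range over the subgraphs of the complete graph on $V$ with at most $D$ edges and no isolated vertices. Write $A_F=\prod_{e\in F}A_e$, and define $B_F$ likewise. Let $[F]$ be the isomorphism class of $F$, and let $N_{[F]}$ be the number of its copies on $V$.

### 7.1 Reduction to one random vector

Take orthonormal vectors $\mathbf u_{[F]}$, and put
$$\Phi(G)=\sum_F\rho^{e(F)}N_{[F]}^{-1/2}A_F\,\mathbf u_{[F]}.$$
Given $G$ and $\pi$, the variables $B_{\pi(e)}$ are independent with means $\rho A_e$. Averaging over $\pi$ gives
$$\mathbb E_{\mathbb P}[B_F\mid G]=\rho^{e(F)}N_{[F]}^{-1}\sum_{F'\cong F}A_{F'},\qquad\text{so}\qquad\sum_F\mathbb E_{\mathbb P}[B_F\mid G]^2=\|\Phi\|^2.$$
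Write $f=\sum_Ff_F(G)B_F$. The $B_F$ are orthonormal under $\mathbb Q$, so Cauchy–Schwarz gives
$$|\mathbb E_{\mathbb P}[f\mid G]|\le\|\Phi(G)\|\ \mathbb E_{\mathbb Q}[f^2\mid G]^{1/2}. \tag{11}$$

Suppose $f$ strongly separates, and normalize it so that $\mathbb E_{\mathbb Q}f=0$ and $\mathbb E_{\mathbb P}f=1$. The graph $G$ has the same law under both measures. In probability, the left side of (11) tends to $1$ and the last factor tends to $0$. To reach a contradiction, it suffices to prove
$$\mathbb E\|\Phi\|=O(1). \tag{12}$$

### 7.2 Separating the dense part

Let $g(J)=e(J)-v(J)$ be the *excess* of a graph $J$. Put $L'=(1-\varepsilon/4)L$ and
$$\psi(J)=e(J)-L'g(J).$$
We have $\psi(J\cup J')+\psi(J\cap J')=\psi(J)+\psi(J')$. So among the subgraphs of $F$ that minimize $\psi$, there is a unique smallest one, $J(F)$.

Deleting an isolated vertex or a leaf lowers $\psi$. Hence $J(F)$ is either empty, or has minimum degree at least $2$ and satisfies $e<L'g$.

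Group the terms of $\Phi$ by $J(F)$ to write $\Phi=\sum_JA_J\Phi_J$. The vector $\Phi_J$ involves only edges outside $J$, so it is independent of $A_J$. By orthonormality and symmetry,
$$\mathbb E\|\Phi_J\|^2=\sum_{F:J(F)=J}\frac{\rho^{2e(F)}}{N_{[F]}}=\frac{Z_{[J]}}{N_{[J]}},\qquad\text{where}\quad Z_{[J]}=\sum_{[F]:\,J(F)\cong J}\rho^{2e(F)}.$$
Since $\mathbb E|A_e|\le2\sqrt q$ and $N_{[J]}\le n^{v(J)}$, the triangle inequality gives
$$\mathbb E\|\Phi\|\le\sum_{[J]}\Big((4d)^{e(J)}\,n^{-g(J)}\,Z_{[J]}\Big)^{1/2}. \tag{13}$$

### 7.3 Counting

**Lemma 11.** Let $a(e,g)$ be the number of unlabelled graphs with minimum degree at least $2$, $e$ edges and excess $g$. For each $y\in(0,1)$ there is $C_y\ge1$ such that $a(e,g)\le C_y(C_yg)^gy^{-e}$, where $0^0=1$.

*Proof.* Such a graph is a disjoint union of cycles and a subdivision of a *kernel*, which is a multigraph of minimum degree at least $3$ and excess $g$. A kernel has at most $2g$ vertices and at most $3g$ edges.

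A connected kernel of excess $j\ge1$ is determined by a spanning tree and a multiset of $j+1$ further edges. So there are at most $16^j\binom{4j^2+j}{j+1}\le(Cj)^j$ of them. Summing over the compositions of $g$, there are at most $(2Cg)^g$ kernels of excess $g$.

Choosing the lengths of the subdivided edges and of the cycles gives
$$\sum_ea(e,g)y^e\le(2Cg)^g(1-y)^{-3g}\prod_{j\ge3}(1-y^j)^{-1},$$
which proves the lemma. ∎

Take $y=x_*^{\varepsilon/8}$ and $c_\varepsilon=1/(2C_y)$. Then $y\ge1/2$ and $y\ge\rho^{\varepsilon/4}$. If $D<1$, then $\|\Phi\|=1$, so assume $D\ge1$. This forces $\tau\le\rho^\varepsilon$. Using also $\tau\ge\rho^2$, we obtain
$$\tau/y\le x_*^{3\varepsilon/8}<1,\qquad C_yD(\tau/y)^{L'}\le C_yD(\rho^{-3\varepsilon/4}\tau)^L\le\tfrac12. \tag{14}$$

Every graph $F$ arises from its 2-core $F_2$ by attaching a rooted tree at each vertex and adding tree components. Give each edge the weight $\rho^2$.

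The total weight of all possible collections of tree components is at most $\prod_{\mathsf t}(1-\rho^{2e(\mathsf t)})^{-1}$, where $\mathsf t$ ranges over unlabelled trees with at least one edge. This is bounded by an absolute constant $C$, because each term $\rho^{2e(\mathsf t)}$ is at most $1/2$ and their sum is at most $T(x_*)<3$.

Since $v(F_2)\le e(F_2)$, the classes $[F]$ with a given 2-core have total weight at most
$$C\rho^{2e(F_2)}T(\rho^2)^{v(F_2)}\le C\tau^{e(F_2)}.$$

Let $J=J(F)$ have excess $g$. Then $J\subseteq F_2$. Every vertex of $F_2$ outside $J$ has degree at least $2$, so $g(F_2)=g+j$ for some $j\ge0$. The inequality $\psi(F_2)\ge\psi(J)$ gives $e(F_2)\ge L'j$. All excesses are at most $D$. So Lemma 11 and (14) yield
$$Z_{[J]}\le C\sum_{j\ge0}\ \sum_{e\ge L'j}C_y(C_yD)^{g+j}(\tau/y)^e=O_\varepsilon\big((C_yD)^g\big).$$

In particular, the empty graph contributes $O_\varepsilon(1)$ to (13). Every other $J$ has $g\ge1$ and $e<L'g$. By Lemma 11 and $y\ge1/2$, these contribute at most
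$$O_\varepsilon(1)\sum_{g\ge1}\ \sum_{e<L'g}\Big((16d)^e(C_yD)^{3g}n^{-g}\Big)^{1/2}\le O_\varepsilon(1)\sum_{g\ge1}\Big(\frac{(16d)^{L'}(C_yD)^3}{n}\Big)^{g/2}.$$
Finally, $(16d)^{L'}=n^{1-\varepsilon/4+o(1)}$ because $d\to\infty$, and $D\le\rho^{-2L}=n^{o(1)}$. So the last sum is $o(1)$. This proves (12), and with it Theorem 4. ∎
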